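\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\def\dfn#1{{\em #1}}

\begin{document}

\title{On deciding tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every odd dimension at least seven there is no algorithm that decides whether a closed contact manifold is tight. This remains true when the manifold and the homotopy class of almost contact structures are fixed. The proof uses branched covers of Bourgeois contact manifolds to encode the word problem in a single subcritical surgery.
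\end{abstract}

\maketitle

\section{Introduction}

Most questions about a contact structure begin with whether it is tight or overtwisted. In dimension 3 an overtwisted structure on a closed manifold is determined by its homotopy class as a plane field \cite{Eliashberg89}, and there are many ways to recognize the structures that are not overtwisted. One can use symplectic fillings, convex surfaces or Floer homology, and tightness can be characterized in terms of supporting open books \cite{HKM}.

Borman, Eliashberg and Murphy \cite{BEM} extended the dichotomy to all dimensions, and Casals, Murphy and Presas \cite{CMP} then found several geometric conditions equivalent to being overtwisted. Each of these asks for a single compact object, such as a loose chart for the Legendrian unknot or a negatively stabilized open book. One can search for such an object, but the conditions do not say when to give up. Tightness in high dimensions is usually proved with a filling or with contact homology, and the shortage of other criteria is a recognized difficulty, see \cite{Zhou}. One would like a criterion for tightness that is necessary, sufficient and can be checked. We show that from dimension 7 on there is none.

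Undecidable problems have appeared in the subject before. Seidel \cite{SeidelBiased} and McLean \cite{McLean} showed that the isomorphism problems for Stein manifolds and for contact manifolds are unsolvable in high dimensions, in McLean's case already on the sphere. The contact manifolds in those papers are Stein fillable, so all of them are tight. As far as we know the decidability of tightness has been open in every dimension above three.

Our contact manifolds will be presented by surgery. If $(N,\xi)$ has dimension at least 7 and $c\in\pi_2(N)$ satisfies $c_1(\xi)(c)=0$, then contact surgery on an isotropic 2--sphere in the class $c$ gives a contact manifold $N(c)$ that depends only on $c$ (see Subsection~\ref{sec:surgery}). We can now state the main theorem.

\begin{theorem}\label{main}
For every $n\geq 3$ there is a closed contact $(2n+1)$--manifold $N$, with elements $x_1,\ldots,x_m\in \pi_1(N)$ and $a,b\in\pi_2(N)$, such that no algorithm takes as input a word $w$ in the $x_i^{\pm1}$ and decides whether
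\[
N(a+w\cdot b-b)
\]
is tight. In fact the set of words giving tight manifolds is not recursively enumerable. Moreover, any two of these manifolds are related by a diffeomorphism that preserves the homotopy class of the almost contact structure.
\end{theorem}

The last sentence shows that the difficulty does not lie in recognizing the underlying manifold or the formal data. The theorem is a consequence of the following exact criterion.

\begin{theorem}\label{groupring}
Let $G$ be a finitely presented group and $n\geq 3$. There is a closed contact $(2n+1)$--manifold $N$, a homomorphism $G\to\pi_1(N)$ and classes $a,b\in\pi_2(N)$ such that, for $\rho$ in the group ring $\Z[G]$,
\[
N(a+\rho\, b) \text{ is overtwisted if and only if } \rho=0.
\]
The smooth manifold $N(a+\rho\, b)$ and its homotopy class of almost contact structures are independent of $\rho$.
\end{theorem}

We also record a consequence for proofs of tightness.

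\begin{corollary}\label{zfc}
If ZFC is consistent, then one of the manifolds in Theorem~\ref{main} is tight but cannot be proved tight in ZFC.
\end{corollary}

One step of the construction is related to an idea from Etnyre and Pancholi's work on Lutz twists \cite{EP}. They make the product of a contact manifold and a torus contact by Bourgeois' method \cite{Bourgeois}, and then pass to a branched cover to gain twisting. We use two similar moves to carry a five dimensional example into dimensions where 2--spheres are subcritical, which is what lets the fundamental group act on the surgery. (We do not use the lemma discussed in the erratum to \cite{EP}.) That branched covers enlarge neighborhoods of contact submanifolds is due to Niederkr\"uger and Presas \cite{NP}. The weak fillability of Bourgeois manifolds and their branched covers is due to Massot, Niederkr\"uger and Wendl \cite{MNW} and Gironella \cite{Gironella}. The five dimensional example comes from Seidel's observation \cite{SeidelDehn} that a squared Dehn twist becomes trivial under a non-exact deformation. Murphy and Siegel \cite{MS} used this observation to build Weinstein domains that become flexible after attaching handles, and their examples are the model for ours.

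\section{Background and Notation}

This section collects the tools we need. Subsection~\ref{sec:ot} lists the facts about overtwisted manifolds that we quote. In Subsection~\ref{sec:surgery} we describe contact surgery and see how it behaves on a product with a large disk. In Subsection~\ref{sec:weak} we keep track of the cohomology class of a weak filling, and Subsection~\ref{sec:graphs} contains two facts from group theory. All contact structures are cooriented. We write $(r,\theta)$ for polar coordinates on $\C$ and $D(R)$ for the open disk of radius $R$.

\subsection{Overtwisted contact structures}\label{sec:ot}
A contact manifold is \dfn{overtwisted} if it contains an overtwisted disk in the sense of \cite{BEM}, and \dfn{tight} otherwise. An overtwisted disk is a compact contractible set with a prescribed germ of contact structure. In particular it lifts to every covering space.

\begin{theorem}[Casals, Murphy and Presas \cite{CMP}]\label{thm:cmp}
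The following hold in dimensions at least 5.
\begin{enumerate}
\item The open book with page $T^*S^2$ and monodromy a left handed Dehn twist supports an overtwisted contact structure.
\item If $(Y,\ker\alpha)$ is overtwisted, then so is $(Y\times\C,\ker(\alpha+r^2\,d\theta))$.
\item Subcritical contact surgery on an overtwisted manifold gives an overtwisted manifold.
\end{enumerate}
\end{theorem}

The open book in (1) is a negative stabilization, so (1) is part of Theorem~1.1 of that paper. Items (2) and (3) are in its Section~3 and Proposition~2.12.

\subsection{Contact surgery}\label{sec:surgery}
A \dfn{framed isotropic sphere} is an embedded isotropic sphere with a trivialization of its conformal symplectic normal bundle. We recall Weinstein's surgery \cite{Weinstein} on such a sphere $S\cong S^{k-1}$ in a contact $(2n+1)$--manifold $Y$. Let $H=T^*\R^k\times\C^{n+1-k}$, with coordinates $(q,p,z)$ and Liouville field $-q\partial_q+2p\partial_p+\frac12z\partial_z$. The hypersurfaces
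\[
H_-=\{|q|=1\}\quad\text{and}\quad H_+=\{|p|^2+|z|^2=1\}
\]
are contact. They contain the spheres $S_-=\{p=z=0\}$ and $S_+=\{q=0\}$, and the Liouville flow gives a contactomorphism $H_-\setminus S_-\to H_+\setminus S_+$. The framing identifies a neighborhood of $S$ with a neighborhood of $S_-$. The surgered manifold $Y(S)$ is obtained by removing $S$ and using this contactomorphism to glue in a neighborhood of the \dfn{belt sphere} $S_+$. The \dfn{trace} of the surgery, $Y\times[0,1]$ with a $k$--handle attached, is a Liouville cobordism from $Y$ to $Y(S)$.

\begin{lemma}\label{lem:sphere}
Let $(Y,\xi)$ have dimension $2n+1\geq 7$ and let $c\in\pi_2(Y)$ satisfy $c_1(\xi)(c)=0$. Then $c$ is represented by a framed isotropic sphere, which is unique up to isotopy through framed isotropic spheres.
\end{lemma}

\begin{proof}
By general position $c$ contains an embedded sphere, unique up to smooth isotopy. A formal isotropic structure on it is a section of a bundle whose fiber is the homotopy fiber of
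\[
U(n)/U(n-2)\to SO(2n+1)/SO(2n-1).
\]
For $n\geq3$ the source is 2--connected and the target is 4--connected, so the fiber is 2--connected. Thus a section exists and is unique up to homotopy. Since $2<n$, the $h$-principle for subcritical isotropic embeddings \cite[Section~12.4]{EM} gives an isotropic sphere, unique up to isotropic isotopy. Its conformal symplectic normal bundle has $c_1=0$ and so is trivial. The framing is unique because $\pi_2(U(n-2))=0$.
\end{proof}

We denote the result of surgery on this sphere by $Y(c)$.

\begin{lemma}\label{lem:fat}
Let $S$ be a framed isotropic sphere in a closed contact manifold $(Y,\ker\alpha)$ of dimension at least 5, and suppose $Y(S)$ is overtwisted. There is an $R$ such that $M(S\times\{0\})$ is overtwisted whenever the contact manifold $M$ contains $(Y\times D(R),\ker(\alpha+r^2\,d\theta))$ as an open subset.
\end{lemma}

\begin{proof}
The contact manifold $Y\times\C$ is the space of Liouville trajectories in the product of $\C$ with the symplectization of $Y$. So it does not depend on $\alpha$, and an open contact embedding $Y\to Y'$ induces an open contact embedding $Y\times\C\to Y'\times\C$.

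The symplectizations of $H_-$ and $H_+$ are the subsets $\{q\neq0\}$ and $\{(p,z)\neq0\}$ of $H$. Let $H'=H\times\C$, which is the surgery model for the same $k$ in the next dimension. Then $H_-\times\C$ is $H'_-$, and $H_+\times\C$ is the open subset of $H_+'$ formed by the trajectories on which $(p,z)\neq0$. Both gluing maps are given by following trajectories, so they agree. It follows that $Y(S)\times\C$ embeds in $(Y\times\C)(S\times\{0\})$.

By Theorem~\ref{thm:cmp}(2) the latter manifold contains an overtwisted disk. It is the increasing union of the open sets $(Y\times D(R))(S\times\{0\})$, so one of them contains the disk. This open set embeds in $M(S\times\{0\})$.
\end{proof}

\subsection{Weak fillings}\label{sec:weak}
Following \cite{MNW}, a compact symplectic manifold $(W,\omega)$ is a \dfn{weak filling} of $(Y^{2n+1},\ker\alpha)$ if $\partial W=Y$ as oriented manifolds and
\begin{equation}\label{eq:weak}
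\alpha\wedge(\omega|_Y+t\,d\alpha)^n>0\quad\text{for all } t\geq0.
\end{equation}

\begin{theorem}[Schmaltz, Suhr and Zehmisch \cite{SSZ}]\label{thm:weak}
A closed contact manifold with a weak filling is tight.
\end{theorem}

For semipositive fillings this was known earlier from \cite{MNW} and \cite{BEM}. We call a class $c\in H^2(Y;\R)$ \dfn{fillable} if $c=[\omega|_Y]$ for some weak filling. Here $Y$ may be disconnected. The next lemma is a version of the collar deformations in \cite{MNW}.

\begin{lemma}\label{lem:extend}
Let $X$ be a Liouville cobordism from $Y$ to $Y'$ and let $c\in H^2(X;\R)$. If $c|_Y$ is fillable, then so is $c|_{Y'}$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Liouville form, $\alpha=\lambda|_Y$, and $(W,\omega)$ a weak filling with $[\omega|_Y]=c|_Y$. By \eqref{eq:weak} the form $\omega|_Y+d(t\alpha)$ is symplectic on $[0,T]\times Y$ for every $T$. It restricts to $\omega|_Y$ on $\{0\}\times Y$, so by the neighborhood theorem for hypersurfaces this collar can be glued to $W$. Represent $c$ by a closed form $\sigma$ that near $Y$ is the pullback of $\omega|_Y$. Then $(X,\sigma+T\,d\lambda)$ glues to the other end of the collar. For large $T$ this form is symplectic and satisfies \eqref{eq:weak} along $Y'$.
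\end{proof}

For the trace of surgeries on circles and 2--spheres, a class on $Y$ extends over $X$ exactly when it vanishes on the 2--spheres. So if a fillable class vanishes on them, the surgered manifold is tight.

\subsection{Groups and graphs}\label{sec:graphs}
By the theorem of Novikov \cite{Novikov} and Boone \cite{Boone} there is a finitely presented group with unsolvable word problem. The words representing the identity are always recursively enumerable, so in such a group the remaining words are not.

Let $\Gamma$ be a wedge of $m$ circles and $F=\pi_1(\Gamma)$ the free group on $x_1,\ldots,x_m$. We need Marshall Hall's completion argument, in the form given by Stallings \cite{Stallings}.

\begin{lemma}\label{lem:hall}
A finite connected subgraph of a covering space of $\Gamma$ is also a subgraph of a finite covering space of $\Gamma$ with the same vertices.
\end{lemma}

\begin{proof}
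The edges lying over $x_i$ define an injection from a subset of the vertices to the set of vertices. Extend it to a permutation and add the corresponding edges.
\end{proof}

\section{Surgery and the group ring}\label{sec:main}

Consider the 5--manifold
\[
Z_0=(S^2\times S^3)\,\#\,(S^2\times S^3)\,\#\,m(S^1\times S^4).
\]
Its fundamental group is $F$, and $\pi_2(Z_0)$ is the free $\Z[F]$--module on the classes $a$ and $b$ coming from the first two summands. Given a cover $\widehat Z_0$ and a point $v$ over the base point, let $a_v$ and $b_v$ be the homology classes of the lifts of $a$ and $b$ at $v$. These form a basis for $H_2(\widehat Z_0)$. For $u\in F$ the lift of $u\cdot b$ at $v$ has class $b_{vu}$, where $vu$ is the endpoint of the lift of $u$ that starts at $v$. All the contact geometry we need is contained in the following lemma.

\begin{lemma}\label{lem:main}
For each $n\geq3$ there is a contact structure $\xi_0$ on $Z_0$ with $c_1(\xi_0)=0$, a product $B$ of $n-2$ closed oriented surfaces, and a contact structure $\xi$ on $Z=Z_0\times B$ such that
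\begin{enumerate}
\item $\xi$ is homotopic to $\xi_0\oplus TB$ as an almost contact structure,
\item $Z(a)$ is overtwisted, and
\item if $\widehat Z_0$ is a finite cover of $Z_0$ and $c\in H^2(\widehat Z_0;\R)$ has $c(a_v)\neq0$ for all $v$, then some fillable class on $\widehat Z_0\times B$ restricts to $c$ on $\widehat Z_0\times\{pt\}$.
\end{enumerate}
\end{lemma}

Let $G=\langle x_1,\ldots,x_m\mid r_1,\ldots,r_l\rangle$. Fix a regular neighborhood $U\subset Z_0$ of an embedded copy of $\Gamma$ that contains the base point and carries the fundamental group. Choose disjoint framed isotropic circles $\gamma_1,\ldots,\gamma_l$ in $U\times B$ representing the elements $(r_j,1)$ of $F\times\pi_1(B)$. We define $N$ to be the result of surgery on these circles. Then $\pi_1(N)=G\times\pi_1(B)$. The classes $a$ and $b$ give elements of $\pi_2(N)$, and by (1) the first Chern class vanishes on the $\Z[G]$--module they generate. Assuming the lemma, we can determine which of the surgeries are tight.

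\begin{theorem}\label{thm:criterion}
For $\rho\in\Z[G]$, the manifold $N(a+\rho\,b)$ is overtwisted if and only if $\rho=0$.
\end{theorem}

\begin{proof}
The manifold $N(a)$ is obtained from $Z(a)$ by surgery on the circles $\gamma_j$. It is overtwisted by Lemma~\ref{lem:main}(2) and Theorem~\ref{thm:cmp}(3).

Now let $\rho\neq0$ and choose a lift $\sum_u\rho_u u\in\Z[F]$. Let $S\subset Z$ be a framed isotropic sphere in the class $a+\sum\rho_u u\cdot b$ that misses the $\gamma_j$, together with a path joining it to the base point. Then $Y=N(a+\rho\,b)$ is the result of surgery on $S$ and the $\gamma_j$. Suppose $Y$ is overtwisted. We will move an overtwisted disk into a weakly fillable manifold.

Fix a map $Z_0\to\Gamma$ inducing the identity on $F$, and compose it with the projection to get a map $Z\to\Gamma$. The Cayley graph $\widetilde\Gamma$ of $G$ is a cover of $\Gamma$ with vertex set $G$. Let $\widetilde Z$ be its pullback to $Z$. The sphere $S$ and the circles $\gamma_j$ all lift to $\widetilde Z$, and surgery on all their lifts gives a cover $\widetilde Y$ of $Y$. So $\widetilde Y$ contains an overtwisted disk.

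The disk is compact. Hence there is a finite collection $\mathcal S$ of the lifted spheres and circles, and a relatively compact open set $O\subset\widetilde Z$ containing them, with the following property. The disk lies in the union of the belt spheres of $\mathcal S$ and the complement in $O$ of all the lifts. In particular surgery on $\mathcal S\subset O$ is overtwisted.

The 2--spheres in $\mathcal S$, with their lifted paths, are based at the points of a finite set $V\subset G$. Choose a finite connected subgraph $\Gamma_0\subset\widetilde\Gamma$ whose interior contains the images of $O$ and of these paths. We also ask that it contain the lift of $u$ starting at $v$ whenever $v\in V$ and $\rho_u\neq0$. By Lemma~\ref{lem:hall} we can complete $\Gamma_0$ to a finite cover of $\Gamma$. Let $\widehat Z=\widehat Z_0\times B$ be its pullback to $Z$. Then $O$ is also an open subset of $\widehat Z$, so the closed manifold $\widehat Y$ obtained from $\widehat Z$ by surgery on $\mathcal S$ is overtwisted.

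The 2--sphere of $\mathcal S$ based at $v$ has homology class
\[
a_v+\sum_u\rho_u\, b_{vu}
\]
in $\widehat Z$. By the choice of $\Gamma_0$, the vertex $vu$ here is the product of $v$ and $u$ in $G$. For a real function $f$ on the vertices of $\Gamma_0$ set $\ell_v(f)=\sum\rho_uf(vu)$. The linear functional $\ell_v$ is not zero, because $v\rho\neq0$ in $\Z[G]$. As $V$ is finite we can pick $f$ with $\ell_v(f)\neq0$ for all $v\in V$. Define $c\in H^2(\widehat Z_0;\R)$ by
\[
c(b_v)=f(v),\qquad c(a_v)=\begin{cases}-\ell_v(f)& v\in V,\\ 1& v\notin V.\end{cases}
\]
Lemma~\ref{lem:main}(3) gives a fillable class on $\widehat Z$ restricting to $c$, and this class vanishes on every 2--sphere in $\mathcal S$. So $\widehat Y$ is weakly fillable by Lemma~\ref{lem:extend}, which contradicts Theorem~\ref{thm:weak}.
\end{proof}

\subsection{A model in dimension five}\label{sec:five}
To prove Lemma~\ref{lem:main} we first need a contact manifold whose tightness depends on a single 2--sphere. Notice that if surgery on the sphere is overtwisted, then by Lemma~\ref{lem:extend} no class vanishing on the sphere can be fillable. The next lemma gives an example where this is the only restriction.

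\begin{lemma}\label{lem:five}
There is a contact structure on $A=S^2\times S^3$ and a Legendrian sphere $L$ generating $\pi_2(A)$ such that $A(L)$ is overtwisted and every non-zero class in $H^2(A;\R)$ is fillable.
\end{lemma}

\begin{proof}
We begin with the circle actions from \cite{SeidelDehn}. Write
\[
T^*S^2=\{x=(u,v)\in\R^3\times\R^3: |u|=1,\ u\cdot v=0\}
\]
and $\lambda=v\cdot du$. Let $\beta$ be the pullback of the area form of $S^2$ and consider the symplectic forms $\omega_s=d\lambda+s\beta$. For $\zeta\in\R^3$ the infinitesimal rotation $X_\zeta=(\zeta\times u,\zeta\times v)$ satisfies
\[
\iota_{X_\zeta}\omega_s=-d(\zeta\cdot\mu_s),\qquad\text{where } \mu_s=u\times v-su.
\]
Set $h_s=|\mu_s|=(|v|^2+s^2)^{1/2}$. Wherever $h_s\neq0$, its Hamiltonian flow $\sigma^s_t$ rotates $x$ through the angle $t$ about the axis $\mu_s(x)$. This is a circle action that preserves $|v|$, and it is smooth in $(s,x)$ away from $\{s=0,v=0\}$. For $s=0$ it is the normalized geodesic flow, which preserves $\lambda$ and whose generator $X$ has $\lambda(X)=|v|$.

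Choose a smooth function $g$ on $[0,\infty)$ with $g(h)=2+h$ on $[0,\frac12]$, $0\leq g'\leq1$ on $[\frac12,1]$, $g'=0$ on $[1,2]$, $g'<0$ on $(2,\infty)$, and $g(3)=0$. Then $g-hg'>0$ on $[0,3]$. For $|s|<\frac14$ let
\[
W_s=\{(x,re^{i\theta})\in T^*S^2\times\C: r^2\leq g(h_s(x))\},
\]
with the symplectic form $\omega_s+d(r^2d\theta)$. If $s\neq0$ this is a smooth compact manifold. It is a disk bundle in the trivial bundle $T^*S^2\oplus\C$ over $S^2$, and so is diffeomorphic to $S^2\times D^4$.

The boundary of $W_0$ is singular along $v=0$, and we repair it with a second chart. For every $s$ let $A_s$ be obtained by gluing
\[
\{r^2=g(h_s),\ v\neq0\}\quad\text{and}\quad \{|v|<\tfrac14\}\times S^1
\]
along the region $0<|v|<\frac14$, using the map
\[
\Psi_s(x,\theta)=\bigl(\sigma^s_{-\theta}(x),\ (2+h_s(x))^{1/2}e^{i\theta}\bigr).
\]
The gluing is smooth in $s$, so the $A_s$ form a smooth family of closed manifolds. When $s\neq0$ the map $\Psi_s$ extends over $v=0$ and identifies $A_s$ with $\partial W_s$. We compute
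\[
\Psi_s^*\bigl(\omega_s+d(r^2d\theta)\bigr)=(\omega_s+d\theta\wedge dh_s)+dh_s\wedge d\theta=\omega_s.
\]
So there is a smooth family of closed 2--forms $\Omega_s$ on the $A_s$, and for $s\neq0$ the form $\Omega_s$ is the restriction of the symplectic form of $W_s$. Similarly
\[
\Psi_0^*(\lambda+r^2d\theta)=\lambda-|v|\,d\theta+(2+|v|)\,d\theta=\lambda+2\,d\theta.
\]
Thus $A=A_0$ carries a 1--form $\alpha$ with $d\alpha=\Omega_0$. It is clearly contact in the second chart. It is contact in the first chart, and induces the boundary orientation, because $g-hg'>0$ says that the Liouville field $v\partial_v+\frac12r\partial_r$ points out of $W_0$.

Let $L$ be the sphere $\{v=0,\theta=0\}$ in the second chart. It is Legendrian in $A$. Trivialize the family $A_s$ so that $L$ is preserved. This identifies $A$ with $\partial W_s\cong S^2\times S^3$ and $L$ with a section. As $s\to0$ the forms $(\Omega_s+t\,d\alpha)/(1+t)$ converge to $d\alpha$, uniformly in $t\geq0$. So for small $s\neq0$ condition \eqref{eq:weak} holds and $W_s$ is a weak filling of $A$. Since $\int_L\Omega_s=4\pi s$, and we may take $s$ of either sign and rescale the symplectic form, every non-zero class is fillable.

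It remains to identify $A(L)$. The function $\theta$ defines an open book supporting $\ker\alpha$, whose page is a disk bundle in $T^*S^2$. The region $|v|\geq1$ is a standard neighborhood of the binding. On $|v|\leq2$ the Reeb field is a positive multiple of $\partial_\theta-g'(|v|)X$, so its return map is $\sigma^0_{-2\pi g'(|v|)}$. This is $\tau^{-2}$, where $\tau=\sigma^0_{\pi g'(|v|)}$, extended over the zero section by the antipodal map, is the right handed Dehn twist. (As a check on the sign, the choice $g=2-h$ gives the opposite twist and a periodic Reeb flow, as it should for the open book of $ST^*S^3$ with monodromy $\tau^2$.) Legendrian surgery on the zero section of a page composes the monodromy with $\tau$, see \cite{vanKoert}. So $A(L)$ has monodromy $\tau^{-1}$ and is overtwisted by Theorem~\ref{thm:cmp}(1).
\end{proof}

\begin{remark}
The fillings $W_s$ are not exact on the boundary, in agreement with the obstructions to strong fillings of left handed twists in \cite{CDvK}. They do show that the open book with page $T^*S^2$ and monodromy $\tau^{-2}$ is tight, which contradicts this case of \cite[Theorem~8.4]{Huang}. Nothing here depends on \cite{Huang}.
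\end{remark}

\subsection{Raising the dimension with branched covers}\label{sec:raise}
A 2--sphere in a contact 5--manifold is not subcritical, so its homotopy class does not determine the surgery. We therefore need to move the model to higher dimensions without losing either of its two properties.

Let $(Y^{2k+1},\ker\alpha)$ be a closed contact manifold and $\Sigma$ a closed oriented surface. We call a 1--form $\eta$ on $Y\times\Sigma$ a \dfn{fibered contact form} over $\alpha$ if it restricts to $\alpha$ on each $Y\times\{pt\}$ and is a positive contact form for the product orientation. For such a form
\begin{equation}\label{eq:split}
\ker\eta=\ker\alpha\oplus E,
\end{equation}
where $E$ is the $d\eta$--orthogonal complement of $\ker\alpha$. The plane field $E$ projects isomorphically onto $T\Sigma$, and $d\eta|_E$ is a positive area form. Sliding $E$ linearly to $T\Sigma$ gives a homotopy of almost contact structures from $\ker\eta$ to $\ker\alpha\oplus T\Sigma$. The two lemmas we need are the following.

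\begin{lemma}\label{lem:branch}
For every $R$ there is a surface $\Sigma$ containing $D(R)$ and a fibered contact form over $\alpha$ on $Y\times\Sigma$ that equals $\alpha+r^2d\theta$ on $Y\times D(R)$.
\end{lemma}

\begin{lemma}\label{lem:fill}
Give $Y\times\Sigma$ any fibered contact form over $\alpha$. If $c\in H^2(Y;\R)$ is fillable, then some fillable class on $Y\times\Sigma$ restricts to $c$ on $Y\times\{pt\}$.
\end{lemma}

Before proving them we show that they complete the construction.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Start with the manifold $A$ of Lemma~\ref{lem:five}. Away from $L$ attach $m$ Weinstein 1--handles, and one 2--handle along a small isotropic circle with the framing for which $c_1$ vanishes on the new sphere. The result is a contact structure $\xi_0$ on $Z_0$ with $a=[L]$. Since $\xi_0|_L\cong TL\otimes\C$, we have $c_1(\xi_0)=0$. By Theorem~\ref{thm:cmp}(3) the manifold $Z_0(L)$ is overtwisted.

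A finite cover $\widehat Z_0$ extends to a cover $\widehat X$ of the trace of these surgeries. The negative end of $\widehat X$ consists of one copy of $A$ for each $v$, and the sphere $L$ in that copy has class $a_v$. As $\widehat X$ is built from $\widehat Z_0$ with handles of index at least 4, every $c\in H^2(\widehat Z_0;\R)$ extends over $\widehat X$. If $c(a_v)\neq0$ for all $v$, then the extension is fillable on the negative end by Lemma~\ref{lem:five}. So $c$ is fillable by Lemma~\ref{lem:extend}.

Now suppose we have built a contact form on $Z_j=Z_0\times\Sigma_1\times\cdots\times\Sigma_j$ and a framed isotropic sphere $L_j$ in the class $a$ with $Z_j(L_j)$ overtwisted. Take $R$ from Lemma~\ref{lem:fat} and apply Lemma~\ref{lem:branch} to get a fibered contact form on $Z_{j+1}=Z_j\times\Sigma_{j+1}$. Surgery on $L_{j+1}=L_j\times\{0\}$ is again overtwisted. Let $Z=Z_{n-2}$. This gives (2), and (1) follows from \eqref{eq:split}. A fibered contact form lifts to a fibered contact form on the product of $\Sigma$ with any cover of $Y$. So (3) follows from $n-2$ applications of Lemma~\ref{lem:fill}.
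\end{proof}

We now carry out the branched cover construction.

\begin{proof}[Proof of Lemma~\ref{lem:branch}]
Consider a form $\eta=\alpha+\sum f_i\nu_i$, where the $f_i$ are functions on $Y$ and the $\nu_i$ are 1--forms on a surface. Expanding gives
\[
\eta\wedge(d\eta)^{k+1}=(k+1)\,\alpha\wedge(d\alpha)^k\wedge K,\qquad
K=\sum_i f_i\,d\nu_i+\sum_{i<j}\{f_i,f_j\}\,\nu_i\wedge\nu_j,
\]
where the function $\{f,f'\}$ on $Y$ is defined by
\[
\{f,f'\}\,\alpha\wedge(d\alpha)^k=(f'df-f\,df')\wedge(d\alpha)^k-k\,\alpha\wedge df\wedge df'\wedge(d\alpha)^{k-1}.
\]
So $\eta$ is a fibered contact form exactly when $K>0$.

Using a supporting open book \cite{Giroux}, Bourgeois \cite{Bourgeois} constructs a contact form $\alpha'+f_1\,d\theta_1+f_2\,d\theta_2$ on $Y\times T^2$ with $\ker\alpha'=\ker\alpha$. After multiplying it by a positive function on $Y$ we may take $\alpha'=\alpha$. Ordering the coordinates suitably we then have $\{f_1,f_2\}>0$ on all of $Y$.

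Let $D_1$ and $D_2$ be disjoint closed disks of radius $r_0$ in $T^2$. Choose a smooth map $\pi\colon T^2\to T^2$ that is constant on each $D_i$ and is an orientation preserving local diffeomorphism elsewhere. (Collapse each disk radially.) Choose also a 1--form $\nu$ on $T^2$ that equals $r^2d\theta$ in polar coordinates near each $D_i$. For
\[
\eta=\alpha+f_1\,\pi^*d\theta_1+f_2\,\pi^*d\theta_2+\delta\nu
\]
we find
\[
K=\{f_1,f_2\}\,\pi^*(d\theta_1\wedge d\theta_2)+\delta\Bigl(d\nu+\sum_i\{f_i,1\}\,\pi^*d\theta_i\wedge\nu\Bigr).
\]
The expression in parentheses equals $d\nu>0$ over $D_1\cup D_2$, so by compactness of $Y$ it is positive over a neighborhood of these disks. The first term is never negative, and it is bounded below by a positive form outside that neighborhood. Hence $K>0$ for small $\delta>0$. Over each $D_i$ we have $\eta=\alpha+\delta r^2d\theta$.

Finally take a $d$--fold cyclic cover of $T^2$ that is totally branched over the centers of $D_1$ and $D_2$. Away from the centers $\eta$ lifts to a contact form. The preimage of each punctured disk has coordinates $(r,\theta')$ with $\theta=d\cdot\theta'$, and there the lift is $\alpha+d\delta\, r^2d\theta'$. If we fill in the punctures using $(r,\theta')$ as polar coordinates, we obtain a closed surface $\Sigma$ and a smooth fibered contact form on $Y\times\Sigma$. Rescaling $r$ shows that it contains $Y\times D(R)$ with $R=r_0(d\delta)^{1/2}$, and $d$ is as large as we like.
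\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fill}]
Let $(W,\omega)$ be a weak filling of $Y$ in the class $c$ and let $\sigma$ be an area form on $\Sigma$. We claim that $(W\times\Sigma,\omega+C\sigma)$ is a weak filling for large $C$. Use \eqref{eq:split} to write the restriction of $\omega+C\sigma+t\,d\eta$ to $\ker\eta$ as $P_t+Q+R_t$. Here $P_t=(\omega+t\,d\alpha)|_{\ker\alpha}$, the mixed term $Q$ comes from $\omega$ alone, and
\[
R_t=(\omega+C\sigma+t\,d\eta)|_E\geq(C-C_0)\,\sigma
\]
for a constant $C_0$. The top power of this form is
\[
(k+1)\,P_t^k\wedge R_t+\tbinom{k+1}{2}P_t^{k-1}\wedge Q^2.
\]
By \eqref{eq:weak} and compactness, $P_t^k\geq\epsilon(1+t)^k(d\alpha)^k$ for some $\epsilon>0$ and all $t\geq0$. The second term is bounded by a constant times $(1+t)^{k-1}$, independently of $C$. So for large $C$ the sum is positive for all $t\geq0$.
\end{proof}

\section{From the word problem to a fixed manifold}

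In this section we finish the proofs of the results in the introduction. What is left is to see that the topology of $N(a+\rho\,b)$ carries no information about $\rho$.

\begin{proof}[Proof of Theorem~\ref{groupring}]
The first statement is Theorem~\ref{thm:criterion}. For the second, lift $\rho$ to $\Z[F]$. We find a diffeomorphism $N(a)\to N(a+\rho\,b)$ in three steps. First we realize $a\mapsto a+\rho\,b$ by a diffeomorphism of $Z_0$. Then we transfer it to $N$ and compare almost contact structures. Lastly we extend it over the handle.

\smallskip
\noindent{\bf Step 1:} The manifold $Z_0$ bounds the boundary connected sum $T$ of two copies of $S^2\times D^4$ and $m$ copies of $S^1\times D^5$, and the inclusion is an isomorphism on $\pi_1$ and $\pi_2$. Write $T$ as $T_0$ with a 2--handle attached, where the handle corresponds to $a$. Its attaching circle $\kappa$ bounds a disk $\Delta_0\subset\partial T_0$, and we may assume $\Delta_0$ and the handle miss $U$. Since $\partial T_0$ has dimension 5, general position gives a second embedded disk $\Delta_1$ that misses $U$, agrees with $\Delta_0$ on a collar of $\kappa$, and differs from $\Delta_0$ by the class $\rho\,b$.

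Shrink $\kappa$ across $\Delta_0$ to a small circle in the collar, and then expand it across $\Delta_1$ back to $\kappa$. The framing of $\kappa$ returns to itself because $T_0$ is spin. This loop of framed circles extends to an isotopy of $T_0$ that is fixed on $U$. Its final map fixes the attaching region, and so extends by the identity over the handle. Reversing the loop if necessary, we get a diffeomorphism $h$ of $Z_0$ with
\[
h|_U=\mathrm{id}\quad\text{and}\quad h_*a=a+\rho\,b.
\]

\smallskip
\noindent{\bf Step 2:} Almost contact structures on an oriented 5--manifold are sections of a bundle with fiber $SO(5)/U(2)=\C P^3$, and $\pi_i(\C P^3)=0$ for $i\leq5$ except when $i=2$. So the only obstruction to a homotopy from $h^*\xi_0$ to $\xi_0$ relative to $U$ lies in $H^2(Z_0,U;\Z)$. This group injects into $H^2(Z_0;\Z)=\Z^2$, where twice the obstruction is the difference of the first Chern classes. Both of these are zero, so the homotopy exists.

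Let $\Phi=h\times\mathrm{id}_B$. By Lemma~\ref{lem:main}(1) we have homotopies
\[
\Phi^*\xi\simeq h^*\xi_0\oplus TB\simeq\xi_0\oplus TB\simeq\xi.
\]
Over $U\times B$ the middle one is constant and the other two are inverse to each other. So we can make the whole homotopy constant near the circles $\gamma_j$. Since $\Phi$ is the identity near these circles, it descends to a diffeomorphism of $N$ that takes $a$ to $a+\rho\,b$ and preserves the homotopy class of the almost contact structure.

\smallskip
\noindent{\bf Step 3:} Let $X_0$ and $X_\rho$ be the traces of the surgeries on $a$ and $a+\rho\,b$. Homotopic 2--spheres in $N$ are smoothly isotopic, and the normal framing of a 2--sphere is unique as $\pi_2(SO(2n-1))=0$. So after an isotopy $\Phi$ extends to a diffeomorphism $X_0\to X_\rho$. This gives two almost complex structures on $X_0$, and by Step~2 they are homotopic over $N$. The obstruction to extending the homotopy across the 3--handle lies in
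\[
\pi_3\bigl(SO(2n+2)/U(n+1)\bigr)=0.
\]
Restricting to the positive end, we see that the diffeomorphism $N(a)\to N(a+\rho\,b)$ preserves the homotopy class of the almost contact structure.
\end{proof}

The remaining two results now follow quickly.

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{groupring} to a group $G$ with unsolvable word problem, and take $\rho=w-1$. Then $N(a+w\cdot b-b)$ is tight exactly when $w\neq1$ in $G$. As recalled in Subsection~\ref{sec:graphs}, the set of such words is not recursively enumerable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zfc}]
The words $w$ for which ZFC proves that $N(a+w\cdot b-b)$ is tight form a recursively enumerable set. If $w=1$ in $G$, then a finite computation and Theorem~\ref{groupring} prove in ZFC that the manifold is overtwisted. So by consistency the set contains only words with $w\neq1$. By Theorem~\ref{main} it cannot contain all of them.
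\end{proof}

\section{Further Discussion}

In the first subsection we show that the infinite cover in the proof of Theorem~\ref{thm:criterion} cannot be replaced by a finite one. In the second we describe two cases that our method leaves open.

\subsection{Finite covers}
Take $G$ to be Higman's group \cite{Higman}, which is finitely presented and infinite but has no non-trivial finite quotient.

\begin{proposition}
If $w\neq1$ in this group, then $Y=N(a+w\cdot b-b)$ is tight and no finite cover of $Y$ is weakly fillable.
\end{proposition}

\begin{proof}
Tightness is Theorem~\ref{thm:criterion}. A finite cover $\widehat Y$ extends over the trace of the surgery and restricts to a finite cover of $N$. The group $G$ acts trivially on its sheets, so each lift of the surgery sphere is homologous to a lift of a sphere $S'$ in the class $a$. Choose $S'$ isotropic and disjoint from the surgery sphere, so that it also lies in $Y$. Its lifts are null-homologous in the covered trace. They are therefore null-homologous in $\widehat Y$, since the trace is built from $\widehat Y$ with handles of index $2n-1\geq5$.

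If $\widehat Y$ were weakly fillable, then by Lemma~\ref{lem:extend} so would be the surgery on all the lifts of $S'$. But this manifold covers $Y(S')$, which is a subcritical surgery on $N(a)$ and hence is overtwisted.
\end{proof}

\subsection{Dimension five and the sphere}
The assumption $n\geq3$ enters through Lemma~\ref{lem:sphere}. In dimension 5 the surgery sphere is Legendrian, and knowing that it is homotopic to $L$ does not tell us that the surgery is overtwisted.

\begin{quest}
Is tightness decidable for closed contact 5--manifolds?
\end{quest}

Although the manifold in Theorem~\ref{main} is fixed, its fundamental group has unsolvable word problem, and our proof of tightness uses its covering spaces. McLean's examples \cite{McLean} suggest that such a group might instead be hidden in the contact structure alone.

\begin{quest}
Is tightness decidable for contact structures on $S^{2n+1}$ when $n\geq2$?
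\end{quest}

\begin{thebibliography}{99}

\bibitem{Boone} W.~W. Boone, \emph{The word problem}, Ann. of Math. \textbf{70} (1959), 207--265.

\bibitem{BEM} M.~S. Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.

\bibitem{Bourgeois} F.~Bourgeois, \emph{Odd dimensional tori are contact manifolds}, Int. Math. Res. Not. (2002), no.~30, 1571--1574.

\bibitem{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. \textbf{32} (2019), 563--604.

\bibitem{CDvK} R.~Chiang, F.~Ding and O.~van Koert, \emph{Non-fillable invariant contact structures on principal circle bundles and left-handed twists}, arXiv:1312.3526.

\bibitem{Eliashberg89} Y.~Eliashberg, \emph{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. \textbf{98} (1989), 623--637.

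\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem{EP} J.~B. Etnyre and D.~M. Pancholi, \emph{On generalizing Lutz twists}, J. London Math. Soc. \textbf{84} (2011), 670--688; with erratum at arXiv:0903.0295.

\bibitem{Gironella} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. \textbf{376} (2020), 957--1008.

\bibitem{Giroux} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 405--414.

\bibitem{Higman} G.~Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem{HKM} K.~Honda, W.~Kazez and G.~Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007), 427--449.

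\bibitem{Huang} Y.~Huang, \emph{On plastikstufe, bordered Legendrian open book and overtwisted contact structures}, arXiv:1607.08262.

\bibitem{vanKoert} O.~van Koert, \emph{Lecture notes on stabilization of contact open books}, M\"unster J. Math. \textbf{10} (2017), 425--455.

\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013), 287--373.

\bibitem{McLean} M.~McLean, \emph{Computability and the growth rate of symplectic homology}, arXiv:1109.4466.

\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. \textbf{22} (2018), 2367--2401.

\bibitem{NP} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. \textbf{14} (2010), 719--754.

\bibitem{Novikov} P.~S. Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}, Trudy Mat. Inst. Steklov. \textbf{44} (1955).

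\bibitem{SSZ} W.~Schmaltz, S.~Suhr and K.~Zehmisch, \emph{Non-fillability of overtwisted contact manifolds via polyfolds}, arXiv:2011.02249.

\bibitem{SeidelBiased} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, Int. Press, 2008, 211--253.

\bibitem{SeidelDehn} P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

\bibitem{Stallings} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem{Weinstein} A.~Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\bibitem{Zhou} Z.~Zhou, \emph{Contact $(+1)$-surgeries and algebraic overtwistedness}, arXiv:2307.12635.

\end{thebibliography}

\end{document}
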